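\documentclass[leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\leC}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Nodal domains of eigenfunctions on triangles]{Lower bounds for the number of nodal domains of all eigenfunctions on a triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Neumann eigenfunction of a Euclidean triangle, or of a compact hyperbolic reflection triangle, has at least $c\lam^{1/8}$ nodal domains, where $\lam$ is the eigenvalue.
The same bound holds on almost every convex polygon with Neumann conditions and on almost every Euclidean triangle with Dirichlet conditions.
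\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact convex polygon in the Euclidean or hyperbolic plane, with outward unit normal $\nu$.
Let $\phi$ be a nonzero real solution of
\[
	-\Delta \phi = \lam \phi, \qquad \lam \ge 1,
\]
which satisfies either the Dirichlet condition $\phi = 0$ or the Neumann condition $\del_\nu \phi = 0$ on $\del M$.
A nodal domain is a component of $\{ \phi \neq 0 \}$ in the interior of $M$, and $N(\phi)$ is the number of nodal domains.
Our aim is a lower bound for $N(\phi)$ which holds for every eigenfunction.

We write $A \leC B$ if $A \le CB$ with a constant $C$ that does not depend on $\phi$ or $\lam$.
Null sets of polygons refer to Lebesgue measure in the coordinates of the vertices.

\begin{Theorem}
\label{th}
Assume one of the following.
\begin{enumerate}
\item[(a)] $M$ is any Euclidean triangle, with Neumann conditions.
\item[(b)] $M$ is any compact hyperbolic triangle whose angles are integer submultiples of $\pi$, with Neumann conditions.
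\item[(c)] $M$ is a convex Euclidean polygon outside a certain null set, with Neumann conditions.
\item[(d)] $M$ is a Euclidean triangle outside a certain null set, with Dirichlet conditions.
\end{enumerate}
Then every eigenfunction satisfies
\[
	\lam^{1/8} \leC N(\phi).
\]
\end{Theorem}

Courant's theorem gives $N(\phi) \leC \lam$, but there is no general lower bound.
Stern found Dirichlet eigenfunctions of the square with arbitrarily large eigenvalue and two nodal domains; see \cite{BH}, and see \cite{L} for the sphere.
The problem is to decide where the number of nodal domains does tend to infinity.

Ghosh, Reznikov, and Sarnak \cite{GRS} produced nodal domains of Hecke--Maass forms on the modular surface by counting sign changes along a curve of symmetry.
For these forms, Zenz \cite{Zenz} recently obtained $\lam^{1/12-\eps}$ sign changes on a fixed compact segment.
Jung and Zelditch \cite{JZ1,JZ2} proved that $N(\phi) \to \infty$ along a subsequence of density one on negatively curved surfaces with a reflection and on dispersing billiards.
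Hezari \cite{H} extended this to ergodic billiards with corners, and Zelditch \cite{Z} gave a logarithmic rate in the case of a reflection.

Zelditch \cite[footnote 1]{Z} singles out as a separate difficulty the problem of proving any unconditional growth along the entire sequence.
The closest earlier result is due to Jang and Jung \cite{JJ}.
They proved $N(\phi) \to \infty$, without a rate, for Hecke eigenfunctions on arithmetic hyperbolic triangles, using arithmetic quantum unique ergodicity.
There are only finitely many such triangles \cite{T}.
Case (b) settles the problem for the even Maass forms of every cocompact triangle group, with a power rate and with no condition on the eigenbasis.
As far as we know, cases (a), (c), and (d) give the first plane domains, other than those solved by separation of variables, on which $N(\phi) \to \infty$ along the entire sequence.

The method has a parallel in lower bounds for the size of nodal sets.
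Extending identities of Dong \cite{D} and of Sogge and Zelditch \cite{SZ}, Ariturk \cite{A} showed that
\[
	\int_M |\phi| \, (\Delta+\lam) f \,dV = \int_{\del M} \big( f |\del_\nu \phi| + |\phi| \del_\nu f \big) \,ds + 2 \int_{\{\phi=0\} \setminus \del M} f |\nabla \phi| \,ds.
\]
Thus $|\phi|$ satisfies Green's identity up to an error carried by the zero set.
A nonnegative function cannot satisfy that identity exactly, so the error has to be large.
As in Hezari and Sogge \cite{HS}, the Cauchy--Schwarz inequality and an $L^1$ estimate then show that the zero set is large.

We borrow this use of an $L^1$ estimate and apply it to the boundary function
\[
	\psi = \phi \big|_{\del M} \quad \text{(Neumann)}, \qquad \psi = \lam^{-1/2} \del_\nu \phi \big|_{\del M} \quad \text{(Dirichlet)}.
\]
Let $Z$ consist of the vertices of $M$ and the points of $\del M$ at which $\psi$ changes sign.

\begin{Theorem}
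\label{signs}
In each case of Theorem \ref{th}, every eigenfunction satisfies
\[
	\lam^{1/8} \leC \# Z.
\]
\end{Theorem}

Here is the mechanism in case (a).
Green's identity says that a wave which leaves one side orthogonally reaches another side obliquely with the same amplitude.
If $\# Z$ is small, this remains true with $|\psi|$ in place of $\psi$.
By an inequality of Fej\'er, a nonnegative function can carry the oblique wave only if it also carries a strictly larger orthogonal wave at the same place.
Repeating this step leads to a contradiction.
Jang and Jung also used positivity, through Bochner's theorem, but they needed to know the limiting distribution of the eigenfunctions.
The iteration makes that knowledge unnecessary.

\section{Proofs}

Put $k = \lam^{1/2}$.
Put $\kappa = 1$ in the Neumann case and $\kappa = 0$ in the Dirichlet case.
By reflection, $\phi$ is analytic up to the interior of each side, and on all of $M$ in case (b).
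By convexity, $\phi$ is in $C^1(M) \cap H^2(M)$; see \cite{G}.
For smooth $v$, Green's identity reads
\begin{equation}
\label{green}
	\int_M \phi \, (\Delta + \lam) v \,dV = \int_{\del M} \big( \phi \, \del_\nu v - v \, \del_\nu \phi \big) \,ds.
\end{equation}

We identify the geodesic line containing a side $S$ with $\R$ by arc length $s$.
Let $\psi_S$ equal $\psi$ on $S$ and vanish on the rest of this line.
Convolutions and Fourier transforms are taken on the line, with $\hat f(\zeta) = \int f e^{-is\zeta} \,ds$.
Norms of $\psi$ are over $\del M$, and $\| \phi \|_\infty$ is over $M$.

A \emph{beam} is a coordinate system $(z,y)$ in which $y$ is the signed distance to a geodesic line and $z$ is arc length along that line.
The metric is then $h(y)^2 dz^2 + dy^2$, where $h = 1$ or $h = \cosh y$.
The \emph{rays} of the beam are the lines of constant $z$, oriented by increasing $y$.
The \emph{normal beam} of $S$ has $S \subset \{ y = 0 \}$ and $M \subset \{ y \ge 0 \}$.
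In the hyperbolic case we only use normal beams.

A side is an \emph{entry}, \emph{exit}, or \emph{glancing} side according as $\del_\nu y$ is negative, positive, or zero on it.
The entry sides together form a Lipschitz graph over $z(M)$, and so do the exit sides.
Define the angle of incidence $\theta \in [0,\pi/2]$ by $\cos \theta = |\del_\nu y|$.
On a side which is not glancing,
\[
	\Big| \frac{dy}{ds} \Big| = \sin \theta, \qquad J := \Big| \frac{ds}{dz} \Big| = \frac{h}{\cos \theta}.
\]

The first lemma is a version of the topological argument in \cite{GRS,JZ2}.
With Courant's theorem, it also shows that $Z$ is finite.

\begin{Lemma}
\label{top}
The function $\psi$ has at most $2N(\phi)$ sign changes in the interiors of the sides.
\end{Lemma}

\begin{proof}
Given $m$ such sign changes, choose points $x_0, \ldots, x_m$ in order along $\del M$, away from the vertices, at which $\psi$ has alternating strict signs.
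A small open half-disc centered at $x_i$ lies in a nodal domain $D_i$, and $D_i \neq D_{i+1}$.
By the Jordan curve theorem, the list $D_0, \ldots, D_m$ has no subsequence $D, D', D, D'$ with $D \neq D'$.

Such a list with $r$ distinct entries has length at most $2r-1$.
Indeed, if some entry is repeated, then any entry between a closest pair of equal entries occurs only once.
Delete it, delete one of its two neighbors if they are equal, and use induction on $r$.
\end{proof}

The next lemma is a boundary counterpart of the inequality between $L^\infty$ and $L^1$ norms in \cite{SZ}.

\begin{Lemma}
\label{sup}
We have
\[
	\| \psi \|_\infty \le 2 \| \phi \|_\infty \leC k^{1/2} \| \psi \|_1.
\]
\end{Lemma}

\begin{proof}
The first inequality is clear in the Neumann case.
In the Dirichlet case, use the normal beam of a side.
The maximum principle gives $|\phi| \le \| \phi \|_\infty (2ky - k^2y^2)$ on $M \cap \{ y \le 1/k \}$, and the inequality follows.

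Let $x$ be an interior point.
There is a vertex $V$ such that $x$ is at distance at least $c(M) > 0$ from every side not containing $V$.
Let $W \supset M$ be the infinite wedge at $V$, with angle $\alpha$.
Let $\mathcal G$ be the outgoing Green's function of $-\Delta - \lam$ on $W$, with the same boundary condition as $\phi$.

In the Euclidean case, let $E(r) = \frac i4 H_0^{(1)}(kr)$, so that $|E(r)| \leC (kr)^{-1/2}$.
For points $x$ and $x'$ with polar coordinates $(r,\vartheta)$ and $(r',\vartheta')$, Sommerfeld's formula \cite{C} is $\mathcal G = \Gamma(\vartheta - \vartheta') \pm \Gamma(\vartheta + \vartheta')$, with the plus sign for Neumann conditions, where
\[
\begin{split}
	\Gamma(t) = {} & \sum_{j \in \mathbb Z, \ |t + 2j\alpha| < \pi} E\big( R(t+2j\alpha) \big) \\
	& - \frac{1}{2\alpha} \sum_\pm \int_0^\infty \frac{E\big( R(\pi + iu) \big) \sin ( \pi(\pi \pm t)/\alpha )}{\cosh(\pi u/\alpha) - \cos ( \pi(\pi \pm t)/\alpha )} \,du
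\end{split}
\]
and $R(t)^2 = r^2 + r'^2 - 2rr' \cos t$.
It extends by continuity to the isolated values of $t$ with $|t+2j\alpha| = \pi$.
Every argument of $E$ here is at least $\dist(x,x')$, and
\[
	\int_0^\infty \frac{|\sin a|}{\cosh u - \cos a} \,du \le \pi.
\]
Hence $|\mathcal G(x,x')| \leC k^{-1/2}$ when $\dist(x,x') \ge c(M)/2$.

In case (b), $\mathcal G$ is a finite sum of mirror images of
\[
	E(r) = \frac{1}{2\pi} \int_r^\infty \frac{e^{it\sqrt{\lam - 1/4}}}{\sqrt{2\cosh t - 2\cosh r}} \,dt.
\]
The same bound follows by splitting the integral at $r + 1/k$ and integrating by parts.

Now let $x'$ lie on a side not containing $V$.
Reflection in $\del W$ and the interior gradient estimate at scale $1/k$ give $|\nabla_{x'} \mathcal G| \leC k^{1/2}$.
By Green's representation formula,
\[
	|\phi(x)| \le \int_{\del M \setminus \del W} \big( |\mathcal G| |\del_\nu \phi| + |\phi| |\nabla_{x'} \mathcal G| \big) \,ds \leC k^{1/2} \| \psi \|_1. \qedhere
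\]
\end{proof}

We also need to know that $\psi$ has little content at frequencies above $k$.

\begin{Lemma}
\label{band}
Fix $\beta$ in $C_c^\infty(\R \setminus [-1,1])$, and let $\beta(D/\Lambda)$ be the Fourier multiplier with symbol $\beta(\zeta/\Lambda)$.
For all $\Lambda \ge k$,
\[
	\| \beta(D/\Lambda) \psi_S \|_1 \leC \Lambda^{-1} \| \phi \|_\infty.
\]
In particular, $|\hat \psi_S(\zeta)| \leC |\zeta|^{-1} \| \phi \|_\infty$ for $|\zeta| \ge 2k$.
\end{Lemma}

\begin{proof}
In the normal beam of $S$, let $v = e^{-i\zeta z - \tau y}$ with $\tau = (\zeta^2 - k^2)^{1/2}$.
Then
\[
	(\Delta + \lam) v = \big( \zeta^2 (1 - h^{-2}) - \tau h'/h \big) v,
\]
which vanishes in the Euclidean case.
The contribution of $S$ to \eqref{green} is $\tau \hat \psi_S(\zeta)$ or $-k \hat \psi_S(\zeta)$.
Solve for $\hat \psi_S(\zeta)$ and multiply by $\beta(\zeta/\Lambda)$.

On the support of this factor, $\tau/\Lambda$ is a smooth function of $\zeta/\Lambda$ with a positive lower bound, uniformly for $k \le \Lambda$.
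So the remaining boundary integrand, as a function of $\zeta$, is the Fourier transform of a function of $L^1$ norm $O(|\psi| e^{-c\Lambda y})$.
For the interior integrand the corresponding bound is $O(|\phi| (\Lambda y^2 + y) e^{-c\Lambda y})$.
The function $y$ grows linearly on the two sides adjacent to $S$ and is bounded below on the other sides of $\del M \setminus S$.
Integrating these bounds proves the lemma.
\end{proof}

From now on, suppose that Theorem \ref{signs} is false for $M$.
Then there is a sequence of eigenfunctions with
\[
	\# Z = o(k^{1/4}),
\]
and necessarily $k \to \infty$.
All limits are along this sequence, and we pass to subsequences freely.
For $K > 0$, define
\[
	g_K(s) = \frac{K e^{-K^2s^2/2}}{\sqrt{2\pi}}, \qquad G_K(s) = \frac{K}{(1 + K|s|)^2}, \qquad \omega(s) = \frac{1}{1 + K \dist(s, Z \cap S)},
\]
where the last formula is for $s$ in the side $S$.
Let
\[
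	f_S = g_K * |\psi_S|.
\]
The following lemma selects a scale and a norm in which $Z$ is invisible.
It is the source of the exponent $1/8$.

\begin{Lemma}
\label{scale}
There are $p \in \{1,2\}$ and $K \to \infty$ with the following properties.
The ratio $\eps = K/k$ tends to zero, and if $p = 1$ then $K^2/k \to 0$.
If $\phi$ is normalized by $\sum_S \| f_S \|_p^p = 1$, then
\[
	\| \psi \|_1 \leC 1, \qquad \| \psi \|_2^2 \leC \eps^{-1}, \qquad \| \omega \psi \|_p \to 0.
\]
\end{Lemma}

\begin{proof}
Note that $\| \omega \|_2^2 \leC \# Z/K$.
The bound $\| \psi \|_1 \leC 1$ follows by integrating $f_S$ over a fixed neighborhood of $S$.

First suppose $\| \psi \|_2^2 \le k^{1/4} \| \psi \|_1^2$ along a subsequence.
Take $p = 1$, and choose $K$ so that $K = o(k^{1/2})$ and $k^{1/4} \# Z = o(K)$.
Then $\| \psi \|_2^2 \le k^{1/4} \leC \eps^{-1}$, and
\[
	\| \omega \psi \|_1^2 \le \| \omega \|_2^2 \| \psi \|_2^2 \leC k^{1/4} \# Z/K \to 0.
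\]

Otherwise take $p = 2$, and choose $\eps \to 0$ so slowly that $\# Z = o(\eps^2 k^{1/4})$.
For every real $\xi$,
\[
	\int_{|\zeta - \xi| \le K} |\hat \psi_S|^2 \,d\zeta \leC \| g_K * (e^{-i\xi s} \psi_S) \|_2^2 \le \| f_S \|_2^2 \le 1.
\]
We can cover $[-2k,2k]$ by $O(1/\eps)$ such intervals.
The integral of $|\hat \psi_S|^2$ over $|\zeta| \ge 2k$ is $O(1)$, by Lemmas \ref{sup} and \ref{band}.
Therefore $\| \psi \|_2^2 \leC \eps^{-1}$.
By Lemma \ref{sup},
\[
	\| \omega \psi \|_2^2 \leC \frac{\# Z}{K} \, k \| \psi \|_1^2 \le \frac{\# Z}{\eps k^{1/4}} \| \psi \|_2^2 \leC \frac{\# Z}{\eps^2 k^{1/4}} \to 0. \qedhere
\]
\end{proof}

Fix these choices and this normalization.
Call a sequence of functions \emph{negligible} if it tends to zero in $L^p$.
Since $G_K \leC G_K * g_K$,
\begin{equation}
\label{schur}
	\big\| G_K * |\psi_S| \big\|_p \leC 1.
\end{equation}
So a kernel of size $o(1) G_K(s-s')$, applied to $\psi_S$, gives a negligible function.
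We use this to freeze smooth coefficients inside Gaussian averages.

If a point of $Z \cap S$ lies between $s$ and $s' \in S$, then $g_{cK}(s-s') \leC G_K(s-s') \omega(s')$ for each fixed $c > 0$.
By Lemma \ref{scale}, such pairs make a negligible contribution to Gaussian averages of $\psi_S$.
In particular, these averages are negligible outside $S$.
Write $|\psi_S| = \sigma \psi_S$, where $\sigma = \pm 1$ is locally constant off $Z$.
Then for any real function $\Psi$, which may vary along the sequence,
\begin{equation}
\label{abs}
	g_K * \big( e^{i\Psi} |\psi_S| \big) = \sigma \, g_K * \big( e^{i\Psi} \psi_S \big) + \text{negligible}.
\end{equation}
This is how we pass between $\psi$ and $|\psi|$.

For a beam and a side $S$ which is not glancing, define
\[
	u_S(z_0) = \int_S g_K(z_0 - z) \, h^{-1/2} (\del_\nu y)^\kappa e^{iky} \psi \,ds.
\]
This function is bounded in $L^p$ and negligible outside $z(S)$.
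We will use only finitely many beams, so we may assume that the weak limits
\[
	\rho_S = \lim f_S^p \,ds, \qquad \mu_S = \lim |u_S|^p \,dz
\]
exist.
By means of $z$, we also regard $\mu_S$ as a measure on $S$.
Let $X$ be the disjoint union of the closed sides, so each vertex appears twice.
The measures $\rho_S$ form a probability measure $\rho$ on $X$.

For the normal beam of $S$, equation \eqref{abs} gives
\begin{equation}
\label{normal}
	\mu_S = \rho_S.
\end{equation}
In the Euclidean case, $\mu_S$ is unchanged if the beam is replaced by its mirror image in $S$, because $z$, $y$, and $|\del_\nu y|$ are unchanged on $S$.

The next lemma is the form in which we use Green's identity.
In the Euclidean case the test functions are plane waves, as in the global relation of Fokas \cite{Fo}.

\begin{Lemma}
\label{transport}
Fix a beam, with no glancing side in the Dirichlet case.
Let $S$ be an entry side, and let $I$ be a compact interval of values of $z$, possibly a point.
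Then
\[
	\mu_S(I)^{1/p} \le \sum_{S' \text{ exit}} \mu_{S'}(I)^{1/p}.
\]
\end{Lemma}

\begin{proof}
For $|\zeta| \le k\sqrt\eps$, put
\[
	\Phi(x,\zeta) = -\zeta z + \int_0^y \sqrt{k^2 - \zeta^2 h(t)^{-2}} \,dt = ky - \zeta z - \frac{\zeta^2}{k} \Theta \Big( y, \frac{\zeta^2}{k^2} \Big).
\]
Here $\Theta$ is smooth and $\del_y \Theta(y,0) = h^{-2}/2 > 0$.
Let $a = (h \, \del_y \Phi/k)^{-1/2}$.
The eikonal and transport equations hold, so $(\Delta + \lam)(a e^{i\Phi}) = (\Delta a) e^{i\Phi} = O(1)$.
On each side, $Q = a (\del_\nu \Phi/k)^\kappa$ is a smooth function of $x$ and $\zeta/k$, and its value at $\zeta = 0$ is
\[
	Q_0 = h^{-1/2} (\del_\nu y)^\kappa.
\]
Let $P(\zeta) = \hat g_K(\zeta) \chi_0(\zeta/(k\sqrt\eps))$, where $\chi_0 \in C_c^\infty(-1,1)$ is real and equals one near zero.
For each side $S'$, define
\[
	b_{S'}(\zeta) = P(\zeta) \int_{S'} Q e^{i\Phi} \psi \,ds.
\]
Apply \eqref{green} to $v = a e^{i\Phi}$ and divide by $k$.
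Since $\| \phi \|_\infty \leC k^{1/2}$, we get $|\sum b_{S'}| \leC k^{-1/2} |P|$, and so
\begin{equation}
\label{sum}
	\Big\| \sum_{S'} b_{S'} \Big\|_2 \leC \eps^{1/2} \to 0.
\end{equation}

Suppose $p = 1$.
Since $K^2/k \to 0$, the difference $P Q e^{-i\zeta^2 \Theta/k} - \hat g_K Q_0$, as a function of $\zeta/K$, tends to zero in the Schwartz space, uniformly in $x$.
So the inverse Fourier transform of $b_{S'}$ is $u_{S'}$ plus a negligible function.
For a glancing side it is negligible, because $Q_0 = 0$.
By \eqref{sum}, the sum of the $u_{S'}$ is negligible on $z(S)$.
For an entry side $S' \neq S$, the intervals $z(S')$ and $z(S)$ have disjoint interiors, so $u_{S'}$ is negligible on $z(S)$.
Therefore $\mu_S$ is at most the sum of the measures $\mu_{S'}$ of the exit sides.

Now suppose $p = 2$.
We first show that $\| b_{S'} \|_2 \to 0$ if $S'$ is glancing.
On such a side, $z$ is constant and $\del_\nu \Phi = \pm \zeta/h$.
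With $\eta = \zeta^2/k$, we have
\[
	\| b_{S'} \|_2^2 \leC \sup_\zeta \frac{P(\zeta)^2 |\zeta|}{k} \int_0^K \bigg| \int_{S'} a h^{-1} e^{iky - i\eta \Theta(y,\eta/k)} \psi \,dy \bigg|^2 d\eta.
\]
The supremum is $O(\eps)$, and $a$ is a smooth function of $y$ and $\eta/k$.
Enlarge the outer integral with a smooth cutoff in $\eta/K$, expand the square, and integrate by parts in $\eta$.
The resulting kernel is $O(G_K(y-y'))$, so the integral is $O(1)$ by \eqref{schur}.

For a fixed real smooth function $\chi(z)$, define $b_{S'}^\chi$ by replacing $\psi$ with $\chi \psi$.
Let $S_1$ and $S_2$ be sides which are not glancing.
We claim that
\begin{equation}
\label{gram}
	\frac{1}{2\pi} \int b_{S_1}^{\chi_1} \overline{b_{S_2}^{\chi_2}} \,d\zeta = \int \chi_1 \chi_2 \, u_{S_1} \overline{u_{S_2}} \,dz + o(1)
\end{equation}
if $S_1 = S_2$, if both are entry sides, or if $\chi_1$ and $\chi_2$ have disjoint supports.
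In all three situations, the points $x \in S_1$ and $x' \in S_2$ which contribute satisfy $|y - y'| \leC |z - z'|$.
For $x \neq x'$, we can therefore write
\[
	\Phi(x,\zeta) - \Phi(x',\zeta) = k(y-y') - (z-z') \eta, \qquad \eta = \zeta + \frac{\zeta^2}{k} \Theta_1(\zeta/k),
\]
where $\Theta_1$ and its derivatives are bounded uniformly in $x$ and $x'$.
Take $\eta$ as the variable of integration.
As a function of $\eta/K$, the new amplitude differs from $\hat g_K(\eta)^2 Q_0(x) Q_0(x')$ by $o(1)$ in the Schwartz space.
So the kernel which multiplies $\chi_1 \psi(x) \, \chi_2 \psi(x')$ is
\[
	Q_0(x) Q_0(x') e^{ik(y-y')} (g_K * g_K)(z-z') + o(1) G_K(z-z').
\]
The second term contributes $o(1)$, by \eqref{schur} and the inequality $G_K \leC G_K * G_K$.
Freezing $\chi_1$ and $\chi_2$ in the first term gives \eqref{gram}.

Choose compactly supported cutoffs $0 \le \chi, \tilde\chi \le 1$, with $\chi = 1$ on $I$ and $\tilde\chi = 1$ near the support of $\chi$.
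By \eqref{gram}, $b_S^\chi$ is bounded in $L^2$.
Take its inner product with the sum in \eqref{sum}, and divide by $2\pi$.
The term $S' = S$ tends to $\int \chi \,d\mu_S$.
The other entry sides and the glancing sides contribute $o(1)$.
For an exit side, write $b_{S'} = b_{S'}^{\tilde\chi} + b_{S'}^{1-\tilde\chi}$, and note that the second part contributes $o(1)$.
By the Cauchy--Schwarz inequality and \eqref{gram},
\[
	\int \chi \,d\mu_S \le \bigg( \int \chi^2 \,d\mu_S \bigg)^{1/2} \sum_{S' \text{ exit}} \bigg( \int \tilde\chi^2 \,d\mu_{S'} \bigg)^{1/2}.
\]
Now shrink the supports of both cutoffs to $I$.
\end{proof}

Positivity enters through the function
\[
	F(\theta) = \max \Big( \cos \frac{3\theta}{2}, \frac12 \Big).
\]
Note that $F(\theta) < 1$ for $0 < \theta < \pi/2$, and $F(\theta) < \cos \theta$ for $0 < \theta < \pi/3$.

\begin{Lemma}
\label{fejer}
Fix a beam and a side $S$ on which $0 < \theta < \pi/2$.
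Then, as measures on $S$,
\[
	\mu_S \le w^p J^{-1} \rho_S, \qquad \text{where} \quad w = F(\theta) \, h^{1/2} (\cos \theta)^{\kappa - 1}.
\]
\end{Lemma}

\begin{proof}
Let $v_j = g_K * (e^{ijky} \psi_S)$, and fix $\delta > 0$.
We first show that on $S$,
\begin{equation}
\label{v1}
	|v_1| \le \big( F(\theta) + 2\delta \big) f_S + \text{negligible}.
\end{equation}
It suffices to prove this near each point $s_0$ of $S$.
Let $\theta_0 = \theta(s_0)$ and $n = \lfloor 1/\sin \theta_0 \rfloor$.
Then $\cos \frac{\pi}{n+2} \le F(\theta_0)$.
This is clear if $n = 1$.
If $n \ge 2$, then $\theta_0 \le \frac\pi3 \sin \theta_0 \le \frac{\pi}{3n}$, so $\frac32 \theta_0 \le \frac{\pi}{n+2}$.

Fej\'er \cite{F} proved that a nonnegative trigonometric polynomial $\sum_{|j| \le n} c_j e^{ijt}$ satisfies $|c_1| \le c_0 \cos \frac{\pi}{n+2}$.
It follows that there is an integer $m$ such that the Fourier coefficients of every finite positive measure on the circle satisfy
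\[
	|c_1| \le \big( F(\theta_0) + \delta \big) c_0 + m \sum_{n < j \le m} |c_j|.
\]
Otherwise a weak limit of probability measures violating this inequality, as $m \to \infty$, would contradict Fej\'er's theorem.
For each $s$, apply the inequality to the image of the measure $g_K(s-s') |\psi_S(s')| \,ds'$ under $s' \mapsto e^{iky(s')}$.
By \eqref{abs},
\[
	|v_1| \le \big( F(\theta_0) + \delta \big) f_S + m \sum_{n < j \le m} |v_j| + \text{negligible}.
\]

Fix $j$ with $n < j \le m$.
Since $j \sin \theta_0 > 1$, there is a smooth cutoff $\chi$, equal to one near a compact neighborhood $U$ of $s_0$, such that $j |dy/ds| > 1$ on its support.
Choose an even $\beta \in C_c^\infty(\R \setminus [-1,1])$ which equals one near these values of $j \, dy/ds$.
By integration by parts, $\chi e^{ijky}$ is uniformly within $O(1/k)$ of a function whose frequencies, divided by $k$, lie in a fixed compact subset of the interior of $\{ \beta = 1 \}$.
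The product of that function with $(1 - \beta(D/k)) \psi_S$ has no frequencies in $[-ck,ck]$.
Thus
\[
	\| v_j \|_{L^2(U)} \leC \| g_K \|_2 \| \beta(D/k) \psi_S \|_1 + \big( k^{-1} + e^{-c/\eps^2} \big) \| \psi \|_2 + o(1).
\]
The first term is $O(\eps^{1/2})$ by Lemmas \ref{sup} and \ref{band}, and the second tends to zero by Lemma \ref{scale}.
So $v_j$ is negligible on $U$.
Since $F$ is continuous, this proves \eqref{v1}.

Freeze the coefficients in the definition of $u_S$.
For $s$ in $S$, this gives
\[
	|u_S(z(s))| = h^{1/2} (\cos \theta)^{\kappa-1} \big| g_{K/J} * (e^{iky} \psi_S) \big|(s) + \text{negligible},
\]
where $h$, $\theta$, and $J$ are evaluated at $s$.
Since $J > 1$, we have $g_{K/J} = g_t * g_K$ with $t = t(s) = K (J^2 - 1)^{-1/2}$.
By Jensen's inequality, the $p$th power of the modulus of the convolution is at most $(g_t * |v_1|^p)(s)$.
The kernels $g_{t(s)}(s-s')$ concentrate on the diagonal, and their integrals over $s \in S$ are at most $1 + o(1)$, uniformly in $s'$.
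Use \eqref{v1}, pass to the limit, and let $\delta \to 0$.
\end{proof}

We now combine these two lemmas along billiard paths.
In case (c), we discard the polygons with two parallel sides.
In case (d), we discard the right and isosceles triangles.

From a point $s$ of a side $S$, follow the ray of the normal beam to an exit side.
In the Neumann case, stop there.
In the Dirichlet case, reflect the beam and continue until the angle of incidence is in $(0,\pi/3)$.
Segments of length zero are allowed.
Write $s \to s'$ if the path stops at $s' \in X$, and attach to this step the values of $\theta$, $J$, and $w$ at $s'$.

Call $s$ a \emph{branch point} if the first segment ends at a vertex common to two exit sides.
There are then two paths, one for each of these sides.
There are finitely many branch points.

\begin{Lemma}
\label{paths}
The paths have a bounded number of segments, stop with $0 < \theta < \pi/2$, and branch only at the end of the first segment.
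Both paths from a branch point stop at the vertex which the first segment hits.
In the Dirichlet case, none of the beams has a glancing side.
There are a constant $q < 1$ and a positive continuous function $H$ on $M$ such that every step $s \to s'$ satisfies
\begin{equation}
\label{gain}
	w \le q \big( H(s')/H(s) \big)^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
In cases (a) and (c), there is one segment and $w = F(\theta)$ takes finitely many values, all less than one.
We take $H = 1$.

In case (d), suppose the path goes from $S_1$ to $S_2$.
These sides meet at an acute angle $\alpha$.
The third side $S_3$ meets $S_1$ at an angle $\alpha'$, and it meets $S_2$ at a vertex $V$ with angle $\gamma$.
At each impact, measure the angle between the ray and the direction along the side toward $V$.
As long as the path alternates between $S_2$ and $S_3$, these angles are
\[
	\vartheta_j = \frac\pi2 - \alpha + j\gamma, \qquad j \ge 0,
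\]
and the angles of incidence are $|\pi/2 - \vartheta_j|$.

If $\vartheta_j \le \pi/6$, then $\alpha \ge \pi/3$.
If also $j \ge 1$, then $\gamma < \pi/6$ and so $\alpha' > \pi/3$.
Thus $\vartheta_j$ is smaller than the angle between $S_1$ and the reflecting side, and the reflected ray moves strictly away from the line of $S_1$.
The reflected beam therefore has two entry sides, and the remaining side is its only exit side.

Let $j$ be the first index with $\vartheta_j > \pi/6$.
If $j = 0$, then $\vartheta_j < \pi/2$.
If $j \ge 2$, then $\vartheta_j < \pi/3$.
If $j = 1$, then $\gamma < 2\pi/3$ and $\gamma \neq \alpha$, so $\vartheta_j < 5\pi/6$ and $\vartheta_j \neq \pi/2$.
Hence the path stops at this impact.
If the first impact is at $V$, then so are all the others.
Finally, $w = F(\theta)/\cos \theta$ takes finitely many values, all less than one, and we again take $H = 1$.

In case (b), the triangle is not obtuse.
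Let $O$ be its incenter, let $r_0$ be its inradius, and put $H = \cosh \dist(\cdot,O)$.
Comparison with an ideal triangle gives $\tanh r_0 < 1/2$.
Consider a step $s \to s'$ of length $L$, between sides which meet at a vertex $V$ with acute angle $\alpha$.
Let $r = \dist(V,s)$.
The formulas for the right triangle $Vss'$ give
\[
	\sin \theta = \cosh r \sin \alpha > 0, \qquad \tanh L \le \sin \theta.
\]
In the normal beam, $H = \cosh y \cosh r_0 \cosh(z - z(O)) - \sinh y \sinh r_0$.
So
\[
	\frac{H(s')}{H(s)} = (1 - \xi) \cosh L, \qquad \text{where} \quad \xi = \frac{\tanh L \, \sinh r_0}{H(s)}.
\]
Since $H(s) \ge \cosh r_0$, we have $\xi < 1/2$.
By the triangle inequality,
\[
	\sinh r_0 = \sinh \dist(V,O) \, \sin \frac\alpha2 \le 2 H(s) \cosh r \, \sin \frac\alpha2 \le \sqrt2 \, H(s) \sin \theta,
\]
and so $\xi \le \sqrt2 \sin^2 \theta$.

If $F(\theta) = 1/2$, the first bound on $\xi$ gives $F(\theta)^2 < 1 - \xi$.
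Otherwise $\theta < 2\pi/9$, and
\[
	\frac{\sin(3\theta/2)}{\sin \theta} = 2\cos \frac\theta2 - \frac{1}{2\cos(\theta/2)} > 1.3.
\]
Then the second bound gives $\xi < \sin^2(3\theta/2) = 1 - F(\theta)^2$.
In both cases $w^2 = F(\theta)^2 \cosh L < H(s')/H(s)$.
The set of steps is compact, so \eqref{gain} follows.
\end{proof}

Each possible sequence of sides defines a smooth map $T_i$ from a closed subinterval of a side, possibly a point, into a side.
It has $|T_i'| = J$, and $\inf J > 1$.
Start from \eqref{normal}, apply Lemma \ref{transport} to each segment, and apply Lemma \ref{fejer} at the end.
For every closed interval $I$ in a side, we obtain
\begin{equation}
\label{main}
	\rho(I)^{1/p} \le \sum_i \bigg( \int_{T_i(I)} w^p J^{-1} \,d\rho \bigg)^{1/p}.
\end{equation}
We will show that no probability measure satisfies \eqref{main}.
Atoms at branch points need separate attention.
For obtuse triangles we use the following lemma, whose proof is a form of Rauzy induction.

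\begin{Lemma}
\label{loops}
Let $A(x) = \ell x + a$ and $B(x) = rx - b$, where $\ell, r > 1$ and $a, b > 0$.
Form two orbits from zero, one beginning with $A$ and the other with $B$.
After the first step, apply $A$ to negative numbers and $B$ to positive numbers.
Suppose both orbits return to zero, and let $J_1$ and $J_2$ be the products of the slopes up to the first returns.
Then
\[
	J_1^{-1} + J_2^{-1} \le 1.
\]
\end{Lemma}

\begin{proof}
We use induction on the total number of steps in the two loops.
We have $B(a) < a$, since otherwise the first orbit would stay in $[a,\infty)$.
Likewise $A(-b) > -b$.
So both loops stay in $[-b,a]$.
Put $u = B(a) = ra - b$ and $v = A(-b) = a - \ell b$, and note that $v < u$.

If $u < 0$, then each $B$ is followed by an $A$.
Replace $B$ by $A \circ B(x) = \ell r x + v$.
This shortens the loops and preserves $J_1$ and $J_2$, so the induction hypothesis applies.
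The case $v > 0$ is symmetric.

Now suppose $v \le 0 \le u$, and put $D = \ell r$.
Each loop begins with one $A$ and one $B$, so $J_1, J_2 \ge D$.
The inequalities $a \le \ell b$ and $b \le ra$ imply
\[
	m := \max(u,-v) \le (D-1) \min(a,b).
\]
Suppose both loops split into consecutive pairs, each containing one $A$ and one $B$.
Then they are the loops of $B \circ A(x) = Dx + u$ and $A \circ B(x) = Dx + v$.
Here $v \neq 0$, since otherwise the first orbit would be $u, Du, D^2u, \ldots$ with $u > 0$.
Similarly $u \neq 0$.
So the induction hypothesis applies again.

Otherwise, after $j \ge 1$ such pairs, one loop reaches a point $x$ with either $x > 0$ and $B(x) \ge 0$, or $x < 0$ and $A(x) \le 0$.
The slope of the next step is then at least $\min(a,b)/|x|$.
The first pair ends in $[-m,m]$, and each later pair sends a point $x'$ to a point of modulus at most $\max(D|x'|,m)$.
Hence $|x| \le D^{j-1} m$.
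The product of the slopes of this loop is therefore at least
\[
	\frac{D^j \min(a,b)}{|x|} \ge \frac{D \min(a,b)}{m} \ge \frac{D}{D-1}.
\]
The product for the other loop is at least $D$, and the reciprocals of these two bounds add up to one.
\end{proof}

\begin{Lemma}
\label{atoms}
The measure $\rho$ has no atoms, provided that in cases (c) and (d) a further null set of polygons is discarded.
\end{Lemma}

\begin{proof}
Put $m(s) = H(s)^{1/2} \rho(\{s\})^{1/p}$.
By \eqref{gain} and \eqref{main},
\[
	m(s) \le q \sum_{s \to s'} m(s'),
\]
with one term for each path.
Suppose no branch point lies on a cycle $s \to \cdots \to s$.
Then a chain of steps visits each branch point at most once, so the number of chains of length $n$ from $s$ is bounded independently of $n$.
Thus $m(s) \leC q^n$ for all $n$, and $m(s) = 0$.

This applies to every triangle in cases (a) and (b) which is not obtuse.
Indeed, a branch point leads to a vertex, a right-angled vertex leads to an acute vertex, and a chain which reaches an acute vertex stays there.

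Next consider cases (c) and (d).
If $s \to s'$, then unfolding the path shows that $s$ is obtained from $s'$ by reflections in the lines of the intermediate sides, followed by the orthogonal projection $\pi_S$ onto the line of $S$.
A branch point $s \in S$ leads to a vertex $V \notin S$ with $\pi_S V = s$.
If $s$ lies on a cycle, then
\begin{equation}
\label{cycle}
	V = \Pi(\pi_S V),
\end{equation}
where $\Pi$ is a word in the reflections and projections associated with the lines of the sides.

For each word, \eqref{cycle} is a real analytic equation on the connected manifold of configurations consisting of a point $V$, two lines through $V$, and one arbitrary line for each remaining side.
This equation does not hold identically.
To see this, let the line of $S$ miss $V$, and let all the other lines coincide with the perpendicular from $V$ to it.
Then every projection and reflection fixes $\pi_S V$, which differs from $V$.
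So each of these countably many equations holds only on a null set of polygons, which we discard.

It remains to treat an obtuse triangle in case (a).
Put the longest side on the horizontal axis and the obtuse vertex at $(0,1)$.
Let $\alpha$ and $\alpha'$ be the left and right acute angles.
The origin is the only branch point.
Two steps from a point $x$ of the longest side lead to
\[
	A(x) = x \sec^2 \alpha + \tan \alpha \quad \text{if } x \le 0, \qquad B(x) = x \sec^2 \alpha' - \tan \alpha' \quad \text{if } x \ge 0.
\]
The products of $w$ over these double steps are $F(\alpha)^2$ and $F(\alpha')^2$.
Follow the two chains from the origin until they first return, and let $W_1$ and $W_2$ be the products of $w$ along them.
For a chain which never returns, this product is zero.
By \eqref{main},
\[
	m(0) \le (W_1 + W_2) \, m(0).
\]

We claim that $W_1 + W_2 < 1$.
This is clear unless both chains return, in which case each of them uses both $A$ and $B$.
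If $\alpha$ or $\alpha'$ is at least $\pi/3$, then $W_1, W_2 \le 1/4$.
Otherwise $F(\alpha) < \cos \alpha$ and $F(\alpha') < \cos \alpha'$, so $W_i < J_i^{-1}$, and Lemma \ref{loops} proves the claim.
Thus $m(0) = 0$.
Every other point has one successor, so $\sup m \le q \sup m$, and $m = 0$.
\end{proof}

The last step is a counting argument for expanding maps, in the manner of Lasota and Yorke \cite{LY}.

\begin{proof}[Proof of Theorem \ref{signs}]
Remove the vertices and the branch points from $X$.
On the remaining finitely many open intervals, the steps define a single map $T$.
Let $\mathcal P_n$ be the finite family of components of the domain of $T^n$.
It covers $X$ up to a finite set.
For $I$ in $\mathcal P_n$, let $J_n(I) = \inf_I |(T^n)'|$, and put
\[
	\Sigma_n = \sum_{I \in \mathcal P_n} J_n(I)^{-1}.
\]
For closed subintervals of a member of $\mathcal P_1$, the sum in \eqref{main} has only one term.
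So \eqref{main} is an inequality between measures there, and we can iterate it.
By \eqref{gain}, the product of $w$ over $n$ steps is $O(q^n)$.
Hence $\rho(I) \leC q^{pn} J_n(I)^{-1}$ for $I$ in $\mathcal P_n$.
By Lemma \ref{atoms},
\begin{equation}
\label{last}
	1 = \rho(X) \leC q^{pn} \Sigma_n,
\end{equation}
with a constant independent of $n$.

Choose $m$ so that $J_m(I) \ge 4$ for all $I$ in $\mathcal P_m$, and let $\delta$ be the least length of a member of $\mathcal P_m$.
The branches of $T$ are uniformly expanding and smooth up to their endpoints.
Summing a geometric series, we see that the oscillation of $\log |(T^n)'|$ on each $I \in \mathcal P_n$ is bounded independently of $n$.
So $T^n(I)$ has length at most $C J_n(I) |I|$, and it meets at most $2 + C J_n(I) |I|/\delta$ members of $\mathcal P_m$.
Therefore
\[
	\Sigma_{n+m} \le \sum_{I \in \mathcal P_n} \frac{2 + C J_n(I) |I|/\delta}{4 J_n(I)} \le \frac12 \Sigma_n + \frac{C |\del M|}{4\delta}.
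\]
Thus $\Sigma_n$ is bounded along the multiples of $m$, which contradicts \eqref{last}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th}]
By Lemma \ref{top}, we have $\# Z \leC N(\phi)$.
The result now follows from Theorem \ref{signs}.
\end{proof}

\begin{Remark}
Theorem \ref{signs} does need exceptions in cases (c) and (d).
For an integer $k$, the Neumann eigenfunction $\cos kx_1 + \cos kx_2$ of the square $[0,2\pi]^2$ is nonnegative on the boundary.
An equilateral triangle can be tiled by $n^2$ smaller ones, and odd reflection of their Dirichlet ground state gives an eigenfunction whose normal derivative never changes sign.

We do not claim that the exponent $1/8$ is sharp.
The proof does not cover Dirichlet conditions on hyperbolic triangles, since the factor $(\cos \theta)^{-1}$ in Lemma \ref{fejer} can destroy \eqref{gain}.
\end{Remark}

\end{document}
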